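\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\title{On self-similarity and symmetry of ancient solutions to the Ricci flow asymptotic to products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Zhang \cite{Z} showed that the conjugate heat kernel of a $\kappa$-solution is Gaussian about a moving center, so that nothing escapes to spatial infinity when the flow is blown down. We use this idea to control linear equations on a $\kappa$-solution whose asymptotic soliton is the product of a Euclidean space and any number of round spheres. We prove that such a solution inherits the rotations of every sphere factor. If it is noncompact and has positive curvature operator, we prove that it is a steady gradient soliton. The results hold in all dimensions, with no assumption of pinching, symmetry, or rate of convergence.

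\tableofcontents

\section{Introduction}

A \emph{$\kappa$-solution} is a complete nonflat Ricci flow $(M^n,g(t))_{t\le0}$ with bounded nonnegative curvature operator that is $\kappa$-noncollapsed on all scales. Perelman \cite[11.9]{P1} conjectured that in dimension three the only noncompact positively curved $\kappa$-solution is the Bryant soliton, and Brendle \cite{Br} proved this. In higher dimensions there are families of examples \cite{Lai,CLL}, so uniqueness fails. Two questions remain. Is a noncompact $\kappa$-solution with positive curvature operator a steady soliton? Does a $\kappa$-solution have the rotational symmetry of its asymptotic soliton? In dimension four, affirmative answers are part of Haslhofer's conjecture \cite{Has}.

We answer both questions when the asymptotic soliton is
\begin{equation}\label{model}
\cC=N\times\R^m,\qquad N=S^{d_1}\times\dots\times S^{d_p},\qquad p\ge1,\ d_i\ge2,\ m\ge0,
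\end{equation}
where $S^{d_i}$ is round, of radius $\sqrt{2(d_i-1)|t|}$.

\begin{theorem}\label{main}
Let $(M,g(t))$ be a noncompact $\kappa$-solution with positive curvature operator which has $\cC$ as an asymptotic soliton. Then $(M,g(t))$ is a steady gradient Ricci soliton, and $p\le m$.
\end{theorem}

The proof rests on the next theorem, which also covers compact solutions.

\begin{theorem}\label{sym}
Let $(M,g(t))$ be a $\kappa$-solution which has $\cC$ as an asymptotic soliton. Then $G=SO(d_1+1)\times\dots\times SO(d_p+1)$ acts on $M$, isometrically for every $g(t)$, with principal orbit $N$. Near each principal orbit the metric is a multiply warped product $g_B+\sum_ir_i^2g_{S^{d_i}}$ over an $m$-dimensional base.
\end{theorem}

\begin{corollary}\label{cor}
A simply connected $\kappa$-solution which has $\cC$ as an asymptotic soliton is the product of a compact $\kappa$-solution, a Euclidean space, and a steady gradient soliton, where some factors may be absent.
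\end{corollary}

The closest earlier results concern a single sphere factor. The neck $S^{n-1}\times\R$ is treated by Brendle--Naff \cite{BN}, Brendle--Daskalopoulos--Naff--Sesum \cite{BDNS} and Hebbar \cite{He}. For $S^d\times\R^m$, Bamler--Lai \cite{BL} find the asymptotics of the flow, and show that a $\kappa$-solution with dominant linear mode is a Bryant soliton times a Euclidean space. Fang \cite{F1} proves $O(3)$-symmetry of positively curved noncollapsed steady solitons in dimension four; see \cite{De,F2} for their classification. The asymptotics of ovals are obtained in \cite{DDSZ} with symmetry as a hypothesis. The analogous classification problem for mean curvature flow is solved in \cite{BL2}.

Our subject is the case of several spheres. It occurs for products of Bryant solitons, and positively curved steady solitons with two rotation groups are constructed in \cite{LP}. It brings two difficulties that are absent for $p=1$. First, the radius of one sphere may oscillate along another sphere. These modes break the symmetry, are not stable, and do not come from diffeomorphisms. We exclude them using the sign of the curvature operator. Second, the Ricci tensor is only one of $p$ modes of size $1/|t|$, and it has to be realized as a Hessian. We show that all $p$ modes are Hessians. We do not treat asymptotic solitons that are nontrivial quotients or have other symmetric factors, and we do not classify the steady solitons that occur.

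Several tools are borrowed. Evolving approximate Killing fields by the heat equation is Brendle's method \cite{Br}. Proposition \ref{local} is modeled on the semi-local maximum principle of Bamler--Kleiner \cite{BK}, whose three-dimensional ingredient, the Anderson--Chow estimate \cite{AC}, we have to replace. The three-circle arguments follow the theory of harmonic functions of polynomial growth \cite{CM,Di}.

Section 2 collects known results. Sections 3 and 4 contain the estimates for the heat equation and the Lichnerowicz equation. Theorem \ref{sym} is proved in Section 5, and Theorem \ref{main} and Corollary \ref{cor} in Section 6.

\section{Preliminaries}

We fix a $\kappa$-solution as in Theorem \ref{sym} and write $\tau=-t$. Constants $c,C$ may depend on this solution, and $\tau_0$ is a large number that is increased finitely many times. Let $\Box=D_t-\Delta$, where $D_t$ is the time derivative in Uhlenbeck's gauge. A tensor field is \emph{caloric} if $\Box v=0$. The Lichnerowicz equation for symmetric $2$-tensors is
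\begin{equation}\label{Lich}
\Box k=2\Rm*k,\qquad(\Rm*k)_{ab}=R_{acbd}k_{cd}.
\end{equation}
It is solved by $\Ric$, by $g+2(t-s)\Ric$, by $\nabla^2u$ for a caloric function $u$, and by $L_Xg$ for a caloric vector field $X$ (see \cite{Br}). Since $k\ge0$ implies $\Rm*k\ge0$, it obeys the comparison principle on bounded domains.

Let $\ell$ be the reduced distance based at a fixed point $(x_0,0)$. Choose $q_\tau$ with $\ell(q_\tau,\tau)\le n/2$, and put $q_0=x_0$. With $R=R(x,t)$, let $P(x,t;A)=B_t(x,AR^{-1/2})\times[t-A^2R^{-1},t]$.

\begin{lemma}[Hamilton \cite{H93}, Perelman \cite{P1,P2}; see \cite{CC,MT,Z}]\label{basic}
\leavevmode
\begin{enumerate}[(a)]
\item $\partial_tR\ge0$ and $|\nabla^j\Rm|\le C_jR^{1+j/2}$. On $P(x,t;A)$ the scalar curvature is comparable to $R(x,t)$, with a constant $C(A)$.
\item $R\le C\ell/\tau$, and $cd^2/\tau-C\le\ell\le Cd^2/\tau+C$, where $d=d_t(\cdot,q_\tau)$.
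\item A sequence of rescalings with $R=1$ at the base points subconverges to a complete $\kappa$-noncollapsed ancient flow with $\Rm\ge0$ that satisfies Hamilton's Harnack inequality. We call it a \emph{limit flow}; its curvature may be unbounded.
\end{enumerate}
\end{lemma}

\begin{proposition}[Perelman \cite{P1}]\label{soliton}
Consider a $\kappa$-solution, or the universal cover of a limit flow. For $\tau_l\to\infty$, the flows $\tau_l^{-1}g(\tau_lt)$ based at $q_{\tau_l}$ subconverge smoothly on $t<0$ to a nonflat shrinking soliton $(N'\times\R^{m'})/\Gamma$. Here $N'$ is a compact simply connected symmetric space with $\Ric=g/2\tau$, and $\Gamma$ is finite. The reduced distances converge to $|\zeta|^2/4\tau+\frac12\dim N'$, where $\zeta$ is the coordinate of $\R^{m'}$, and the reduced volumes converge. If the flow is a product, each nonflat factor gives a nonflat factor of the soliton.
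\end{proposition}

This is \cite[11.2]{P1}. Its proof uses the curvature bound only through the Harnack inequality, because the theory of $\ell$ needs only a lower Ricci bound \cite{Ye}. So it applies to limit flows. On a product $\ell$ is a sum, and the proof of nonflatness applies to each factor. The form of the soliton follows from \cite{MW} and the classification of closed manifolds with $\Rm\ge0$ \cite{BW,CT,CLN}.

We call such a sequence a \emph{blow-down}, and pass to subsequences without comment. Put $\mathsf B(\tau)=B_{-\tau}(q_\tau,L\sqrt\tau)$. In the soliton, $\mathsf B(1)\supset\{|\zeta|\le L-C\}$ and $\mathsf B(\frac12)\subset\{|\zeta|\le L/\sqrt2+C\}$. Hence, given $\theta>0$, the following holds for large $L$.
\begin{equation}\label{mass}
\parbox{0.84\textwidth}{There is a cutoff $0\le\chi(\zeta)\le1$, supported in $\mathsf B(1)$, such that the solution of the heat equation on $\{|\zeta|<2L\}$ with data $\chi$ at $t=-1$ and zero lateral values is at least $1-\theta$ on $\mathsf B(\frac12)$ at $t=-\frac12$.}
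\end{equation}

\begin{lemma}
Every blow-down of $M$ converges to $\cC$.
\end{lemma}

\begin{proof}
The possible solitons are locally symmetric and self-similar, and have finitely many local types. So for large $\tau$ the tensor $\tau\Rm(q_\tau,-\tau)$ is close to one of finitely many models, and to the same one throughout $[\tau,2\tau]$. Thus every limit is a quotient $\cC/\Gamma$. Its reduced volume is that of $\cC$ divided by $|\Gamma|$, and equals the asymptotic reduced volume of $M$. Hence $\Gamma$ is trivial.
\end{proof}

For large $\tau$ we may therefore fix charts $\Phi_\tau$, defined on exhausting subsets of $\cC$, in which the flow rescaled by $\tau$ converges to $\cC$ as $\tau\to\infty$. Let $\nu_{x,t;s}$ be the conjugate heat kernel measure at time $s$ based at $(x,t)$, and let $\nu_t=\nu_{x_0,0;t}$. The next result is our starting point. It combines the concentration inequality of Hein--Naber \cite{HN} with Perelman's lower bound for the kernel.

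\begin{proposition}[Zhang \cite{Z}]\label{gauss}
The density of $\nu_t$ is at most $C\tau^{-n/2}\exp(-c\,d_t(\cdot,q_\tau)^2/\tau)$, with constants independent of the base point. In a blow-down it converges smoothly to the normalized soliton measure.
\end{proposition}

We center the charts so that the limit measure is the uniform measure on $N$ times $(4\pi\tau)^{-m/2}e^{-|\zeta|^2/4\tau}d\zeta$. Define
\[
\rho(x,t)=\sqrt\tau+\int d_t(x,\cdot)\,d\nu_t,\qquad I_v(\tau)=\Big(\int|v|^2d\nu_{-\tau}\Big)^{1/2}.
\]

\begin{lemma}\label{rho}
\leavevmode
\begin{enumerate}[(a)]
\item $\rho$ is comparable to $\sqrt\tau+d_t(\cdot,q_\tau)$. Moreover $\int e^{c\rho^2/\tau}d\nu_t\le C$ and $R\le C\rho^2/\tau^2$.
\item $\rho\le\rho(x,t)+C(A)R(x,t)^{-1/2}$ on $P(x,t;A)$.
\item If $R\rho^2\le A$ at a point, then $R\ge c(A)/(1+\tau)$ there. In particular $R\ge c(1+\rho)^{-2}$ everywhere.
\end{enumerate}
\end{lemma}

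\begin{proof}
Part (a) follows from Proposition \ref{gauss}, volume comparison and Lemma \ref{basic}(b).

For (b), the gradient estimate for the heat equation gives $W_1(\nu_{x,t;s},\nu_s)\le W_1(\delta_x,\nu_t)$, where $W_1$ is the Wasserstein distance (see \cite{Ba}). Let $(y,s)\in P(x,t;A)$. The constant curve shows that the reduced distance from $(x,t)$ to $(x,s)$ is at most $C(A)$. By Lemma \ref{basic} and Proposition \ref{gauss}, both based at $(x,t)$, we get $W_1(\delta_y,\nu_{x,t;s})\le C(A)R(x,t)^{-1/2}$. Now use the triangle inequality.

In (c), Lemma \ref{basic}(a) gives $R(q_\tau,t)\le C(A)R(x,t)$, while $R(q_\tau,t)\ge c/(1+\tau)$ because $\cC$ is nonflat.
\end{proof}

If $v$ is caloric or solves \eqref{Lich}, interior estimates give $|\nabla^jv|(x,t)\le C_jR^{j/2}\sup_{P(x,t;1)}|v|$. By Lemma \ref{rho}, bounds that are polynomial in $\rho/\sqrt\tau$ therefore pass to derivatives, and such bounds let all integrals against $\nu_t$ pass to the limit in a blow-down. We use these facts freely.

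On $\cC$, let $T_i$ be the tangent bundle of $S^{d_i}$, let $g_i=g(t)|_{T_i}$, and let $e_i$ denote any unit vector in $T_i$. Separation of variables expands a solution with finite $I_v$ into orthogonal modes, so that $I_v(\tau)^2=\sum_jc_j^2\tau^{2\gamma_j}$. We call $\gamma_j$ the \emph{rate} of the mode. The rates form a discrete set. Put $b_j=\frac{d_j}{2(d_j-1)}\in(\frac12,1]$.

\begin{lemma}\label{modes}
On $\cC$ the following hold.
\begin{enumerate}[(a)]
\item The caloric functions of rate at most $\frac12$ are spanned by $1,\zeta^1,\dots,\zeta^m$.
\item The caloric vector fields of rate at most $\frac12$ are spanned by the affine vector fields of $\R^m$, the Lie algebra $\mathfrak g$ of $G$ (rate $\frac12$), and time-dependent multiples of the gradients of the first spherical harmonics.
\item The solutions of \eqref{Lich} of rate at most $0$ are spanned by the following: $\tau^{-1}Qg_i$, where $Q$ is a caloric polynomial on $\R^m$ of degree $0,1,2$ (rates $-1,-\frac12,0$); constant symmetric tensors on $\R^m$ (rate $0$); and $\tau^{b_j-1}\varphi g_i$, where $\varphi$ is a first harmonic on $S^{d_j}$ (rate $b_j-1$).
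\end{enumerate}
\end{lemma}

\begin{proof}
The rate of a caloric mode is an eigenvalue of $-\Delta_N$ at $\tau=1$ plus half the degree of a Hermite polynomial. On $S^d$, after multiplication by $2(d-1)$, the eigenvalues on functions are $0,d,2d+2,\dots$. On vector fields they are $1$ (gradients of first harmonics), $d-1$ (Killing fields), and numbers greater than $d-1$. This gives (a) and (b). The term $2\Rm*k$ lowers the rate by $1$ on multiples of $g_i$, raises it on trace-free tensors on $T_i$, and vanishes on the other blocks. The off-diagonal blocks have no parallel sections. This gives (c).
\end{proof}

Fix $\eps\in(0,\frac1{100})$ so small that none of these three equations has a rate in $(\gamma,\gamma+3\eps]$ for $\gamma\in\{-\frac12,0,\frac12\}$.

\section{Estimates on the heat equation}

All fields below grow at most polynomially in space, so Duhamel's formula applies. If $\Box v=F$ and $\tau<\sigma$, it gives
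\begin{equation}\label{duh}
I_v(\tau)\le I_v(\sigma)+\int_\tau^\sigma I_F .
\end{equation}

\begin{lemma}\label{tight}
If $v$ is caloric on $M\times[s,0]$, then
\begin{equation}\label{har}
|v|^2(x,t)\le2I_v(-s)^2\exp\Big(\frac{2\rho(x,t)^2}{t-s}\Big).
\end{equation}
Consequently there is $K>1$ with the following property. If, in a blow-down, $v_l$ are caloric and $I_{v_l}(K\sigma)$ is bounded, then $v_l$ subconverge smoothly on $-K\sigma<t<0$, and $I_{v_l}(\tau)$ converges for $0<\tau\le\sigma$.
\end{lemma}

\begin{proof}
We recall the proof of Wang's Harnack inequality \cite{W}. Let $H_{t,s}$ be the heat operator, which satisfies $|\nabla H_{t,s}f|\le H_{t,s}|\nabla f|$. Let $\gamma:[s,t]\to M$ be a minimizing $g(t)$-geodesic from $y$ to $x$. Put $f_r=H_{r,s}|v|$ and $\phi(r)=H_{t,r}(f_r^2)(\gamma(r))$. Then
\[
\phi'\le-2H_{t,r}|\nabla f_r|^2+2|\gamma'|H_{t,r}(f_r|\nabla f_r|)\le\tfrac12|\gamma'|^2\phi .
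\]
Hence $|v|^2(x,t)\le H_{t,s}(|v|^2)(y)\exp\big(d_t(x,y)^2/2(t-s)\big)$. Integrate in $y$ over $B_t(x,2\rho)$, which has $\nu_t$-measure at least $\frac12$, to get \eqref{har}. For large $K$, \eqref{har} and Lemma \ref{rho}(a) make $|v_l|^2$ uniformly integrable.
\end{proof}

\begin{proposition}\label{spaces}
There are finite-dimensional spaces $\cL$ of caloric functions and $\cX$ of caloric vector fields on $M\times(-\infty,0]$ with the following properties. For $\sigma\ge\tau\ge\tau_0$ their elements satisfy
\begin{equation}\label{grow}
I_v(\sigma)\le C(\sigma/\tau)^{\frac12+\eps}I_v(\tau),\qquad|v|\le CI_v(\tau)(1+\rho/\sqrt\tau)^{1+2\eps}.
\end{equation}
In every blow-down, $L^2(\nu_{-1})$-orthonormal bases of $\cL$ and $\cX$ subconverge smoothly to orthonormal bases of the spaces in Lemma \ref{modes}(a) and (b).
\end{proposition}

\begin{proof}
Let $\gamma=\frac12+\eps$. For $\tau\ge\tau_0$, caloric fields on $[-K\tau,0]$ satisfy
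\begin{equation}\label{three}
I_v(K\tau)\le K^\gamma I_v(\tau)\quad\Longrightarrow\quad I_v(\tau)\le K^\gamma I_v(\tau/K).
\end{equation}
Otherwise Lemma \ref{tight} gives a solution on $\cC$ with $I(1)=1$, $I(1/K)\le K^{-\gamma}$, and $I(\sigma)\le K^\gamma$ for $\sigma<K$. Then $\sum c_j^2(K^{2(\gamma_j-\gamma)}+K^{2(\gamma-\gamma_j)}-2)\le0$. This is impossible, since $\gamma$ is not a rate.

Cut off the fields of Lemma \ref{modes}(a), or (b), at time $-1$ outside a large fixed compact set. The solutions on $\cC$ with these nonzero data satisfy $I(1)<K^\gamma I(1/K)$. Transplant the data to $M$ at time $-\tau_j=-K^j\tau_0$ by the chart $\Phi_{\tau_j}$, and solve the heat equation. For large $j$ the solutions satisfy $I(\tau_j)\le K^\gamma I(\tau_j/K)$. By \eqref{three}, $I(\tau_{i+1})\le K^\gamma I(\tau_i)$ for all $0\le i<j$. Take bases orthonormal in $L^2(\nu_{-\tau_0})$ and let $j\to\infty$, using \eqref{har}. This gives spaces of the required dimensions which satisfy the first inequality of \eqref{grow}. The second follows from \eqref{har} with $-s=2(\tau+\rho^2)$. By Lemma \ref{tight}, an orthonormal basis blows down to an orthonormal family with rates at most $\gamma$, which is a basis by counting dimensions.
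\end{proof}

\begin{lemma}\label{inhom}
Let $(\gamma,\mathcal W)$ be $(\frac14,\R)$ or $(\frac12+3\eps,\cL)$, and let $\tau\ge\tau_0$. Let $\xi$ be a function with $\Box\xi=F$ and $I_\xi(\sigma)=O(\sigma^\gamma)$, orthogonal to $\mathcal W$ in $L^2(\nu_{-\tau})$. Then
\[
\sup_{\sigma\ge\tau}\sigma^{-\gamma}I_\xi(\sigma)\le C\sup_{\sigma\ge\tau}\sigma^{1-\gamma}I_F(\sigma).
\]
\end{lemma}

\begin{proof}
Suppose that the ratio of the right supremum to the left one tends to zero for a sequence $\xi_l$ with $\tau_l\to\infty$. Choose $\sigma_l\ge\tau_l$ where the left supremum is attained up to a factor $2$. Blow down by $\sigma_l$ and normalize $I_{\xi_l}(1)=1$. By \eqref{duh}, on compact time intervals $\xi_l$ differs from a caloric function by $o(1)$ in $L^2(\nu_t)$. Lemma \ref{tight} gives a caloric limit with $I(1)=1$ and $I(\sigma)\le2\sigma^\gamma$ for $\sigma>\sigma_*=\lim\tau_l/\sigma_l$. If $\sigma_*=0$, the limit vanishes because $\gamma$ is not a rate. If $\sigma_*>0$, it lies in the limit of $\mathcal W$ and is orthogonal to that limit, so again it vanishes. This is a contradiction.
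\end{proof}

In particular $\cL$ contains the constants. Nonconstant elements of $\cL$, normalized to have mean zero, blow down to nonzero linear functions. So, uniformly in such $u$, as $\tau\to\infty$,
\begin{equation}\label{eta}
\frac{I_{\nabla u}(2\tau)}{I_{\nabla u}(\tau)}\to1,\qquad\eta(\tau):=\max_u\frac{\sqrt\tau\,I_{\nabla^2u}(\tau)}{I_{\nabla u}(\tau)}\to0 .
\end{equation}

\section{Estimates on the Lichnerowicz equation}

The potential in \eqref{Lich} is large far from $q_\tau$, so Gaussian decay alone does not prevent loss at infinity. We show that a solution is nevertheless controlled by its values near the points $q_\tau$.

We use the following truncation. For a symmetric form $S\ge0$ and $a>0$, set
\begin{equation}\label{trunc}
S^{[a]}(v,v)=\min_w\big(S(w,w)+a|v-w|^2\big).
\end{equation}
Thus $S^{[a]}=aS(S+a)^{-1}$ depends smoothly on $S$, and $0\le S^{[a]}\le S$ and $S^{[a]}\le a$. If $S(w,w)\ge c$ for $|w-v|\le\theta$, then $S^{[a]}(v,v)\ge\min(c,a\theta^2)$.

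\begin{lemma}\label{amp}
For $0<\beta\le\frac1{4n}$ there is $A$ with the following property. Rescale so that $R(x,t)=1$. If $S\ge0$ solves \eqref{Lich} on $P(x,t;A)$ and $S\ge R^{-1/8}(\Ric-\beta Rg)$ there, then $S(v,v)\ge2$ for every unit $v\in T_xM$ with $\Ric(v,v)\ge\beta$.
\end{lemma}

\begin{proof}
Take counterexamples $S_l,v_l$ with $A_l\to\infty$. Pass to a limit flow, with base point $(x_\infty,0)$ and $v_l\to v$, and pull everything back to its universal cover $M_\infty$. The points $q_\tau$ and balls $\mathsf B(\tau)$ now refer to $M_\infty$. Write $Z=\Ric-\beta Rg$. Since $S_l\ge0$, an inequality $S_l\ge aZ$ persists when $a$ is replaced by a smaller nonnegative function.

We first show that there are $L,\tau_1$ such that, for each $\tau\ge\tau_1$ and all large $l$,
\begin{equation}\label{step}
S_l\ge aZ\text{ on }\mathsf B(\tau)\times\{-\tau\}\quad\Longrightarrow\quad S_l\ge2^{-1/16}aZ\text{ on }\mathsf B(\tau/2)\times\{-\tau/2\}.
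\end{equation}
On an asymptotic soliton of $M_\infty$, solve \eqref{Lich} on the domain in \eqref{mass}, with data $\chi Z$ and zero lateral values. Let $h$ be the scalar solution in \eqref{mass}. The solution is $hZ$ on the compact factor. At $t=-\frac12$ it is $\frac12hZ$ on the flat factor, where $Z<0$. For small $\theta$ it therefore exceeds $2^{-1/16}Z$ strictly on $\mathsf B(\frac12)$. This strict inequality is stable under perturbation of the flow, so Proposition \ref{soliton} and the comparison principle give \eqref{step}.

By hypothesis $S_l\ge c\,2^{j/8}Z$ on $\mathsf B(2^j\tau_1)$, for fixed $j$ and large $l$. Applying \eqref{step} $j$ times, we find $a_l\to\infty$ with $S_l\ge a_lZ$ on $\mathsf B(\tau_1)\times\{-\tau_1\}$.

The parallel translates of $v$ at time $0$ span the tangent bundle of a de Rham factor $M_1$ of $M_\infty$, which is nonflat because $\Ric(v,v)\ge\beta$. By Hamilton's strong maximum principle \cite{H86}, the splitting extends to all earlier times. By Proposition \ref{soliton}, we may take $\tau_1$ so large that some unit $e\in TM_1$ at $(q_{\tau_1},-\tau_1)$ has $Z(e,e)>0$. Extend $e$ to a local section of $TM_1$. By \eqref{trunc}, the forms $(S_l/a_l)^{[1]}$ are at least some $c>0$ on $e$, near $q_{\tau_1}$.

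Let $\Omega$ be a bounded connected domain containing $x_\infty$ and $q_{\tau_1}$, so large that parallel translation of $v$ inside $\Omega$ spans $TM_1$. Let $S_l'$ solve \eqref{Lich} on $\Omega\times[-\tau_1,0]$ with zero lateral values and with these truncations, cut off near $q_{\tau_1}$, as data. Then $0\le S_l'\le S_l/a_l$, and $S_l'$ is bounded. A limit $S'\ge0$ has $S'(v,v)=0$. By the strong maximum principle, null vectors of $S'$ remain null under parallel translation in space and backward in time. Hence $S'$ vanishes on $TM_1$. But the equation shows that $S'$ attains a weak limit of the data as $t\downarrow-\tau_1$, and that limit is at least $c$ on $e$. This is a contradiction.
\end{proof}

Call a solution of \eqref{Lich} on $M\times(-\infty,0]$ \emph{admissible} if $|k|\le C(1+\rho)^2$. Examples are $\Ric$, $L_Xg$ for $X\in\cX$, and $\nabla^2u$ for $u\in\cL$. Let $k^+$ be the positive part of $k$, and put
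\[
U(\tau)=\{\rho\le L_0\sqrt\tau\}\cap\{t=-\tau\},\qquad\|k\|_{\tau,\gamma}=\sup_{\sigma\ge\tau}\,(\sigma/\tau)^{-\gamma}\sup_{U(\sigma)}|k| .
\]

\begin{proposition}\label{local}
There are $L_0,C,\tau_0$ such that, for admissible $k$, $\gamma\in[-\frac34,\frac12]$ and $\tau\ge\tau_0$,
\[
k\le C\tau\|k^+\|_{\tau,\gamma}\,R\,(1+\rho/\sqrt\tau)^{2\gamma+2}g\qquad\text{on }M\times(-\infty,0].
\]
\end{proposition}

\begin{proof}
Let $r\ge1$ and $\lambda>0$, and let $\beta$ be a small constant fixed below. Put
\[
\varrho=\rho+r,\quad\Theta=\varrho^{2\gamma+2}+\lambda\varrho^5,\quad D=\min\{\tfrac12,(R\varrho^2)^{-1/8}\},\quad\delta=\min\{1,(R\varrho^2)^{-1/4}\}.
\]
For unit vectors $v$ define
\[
W(v)=\Theta\,\big[\Ric(v,v)-D\,(\Ric(v,v)-\beta R)_++\delta R\big].
\]
Then $\Theta\delta R\le W\le2\Theta R$. Also $W$ is nondecreasing in $\varrho$, since $2\gamma+2\ge\frac12$. By Lemma \ref{rho}(c) and the boundedness of $R$, we have $|k|/W\to0$ as $\varrho\to\infty$. We may assume $k^+\ne0$. Then $\Lambda=\sup k(v,v)/W(v)$ is positive and is attained at some $(x,t,v)$. We show that $R\varrho^2$ is bounded at $(x,t)$, independently of $k,\gamma,r,\lambda$.

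Rescale so that $R(x,t)=1$, and divide $k$ by $\Lambda\Theta(x,t)$. Suppose that $\varrho_0=\varrho(x,t)$ is large, and put $D_0=\varrho_0^{-1/4}$ and $\delta_0=\varrho_0^{-1/2}$. By Lemma \ref{rho}(b), $\varrho\le\varrho_0+C(A)$ on $P(x,t;A)$. So for unit vectors $w$ in this neighborhood,
\begin{equation}\label{near}
(\Ric-k)(w,w)\ge D_0R^{-1/8}(\Ric(w,w)-\beta R)_+-\delta_0R^{3/4}-C(A)\delta_0^2,
\end{equation}
while at $(x,t)$
\begin{equation}\label{touch}
(\Ric-k)(v,v)=D_0(\Ric(v,v)-\beta)_+-\delta_0 .
\end{equation}

\emph{Case 1: $\Ric(v,v)\le\beta$.} The tensor $S=\delta_0^{-1}(\Ric-k)+(R^{3/4}+C\delta_0)g$ is nonnegative on $P(x,t;1)$, and $S(v,v)=C\delta_0$. Since $\Box R^{3/4}\ge\frac32R^{-1/4}|\Ric|^2\ge c$, we have
\[
\Box S-2\Rm*S\ge cg-C\Ric .
\]
On a parabolic neighborhood of a small definite size, with initial time $t_1$, choose a bounded function $\phi$ with $\Box\phi\le c$, $\phi(x,t)=c_1>0$, and $\phi\le0$ on the parabolic boundary. The comparison principle gives $S\ge\phi g-C(t'-t_1)\Ric$ at times $t'$. Hence $C\delta_0\ge c_1-C_1\beta$, where $c_1,C_1$ do not depend on $\beta$. Fix $\beta\le\min\{\frac1{4n},\frac{c_1}{2C_1}\}$. Then this case is impossible for large $\varrho_0$.

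\emph{Case 2: $\Ric(v,v)>\beta$.} Take $A$ from Lemma \ref{amp}. By \eqref{near}, the solution
\[
S=D_0^{-1}(\Ric-k)+C(A)\delta_0D_0^{-1}\big(g+2(t'-t+A^2)\Ric\big)
\]
satisfies the hypotheses of that lemma. By \eqref{touch}, $S(v,v)<2$ for large $\varrho_0$. So this case is also impossible.

Return to the original scale. We have shown $R\varrho^2\le C$ at $(x,t)$. By Lemma \ref{rho}(c), $R\ge c/(1+|t|)$ there, so $|t|\ge c_0\varrho^2$ if $r$ is large. Take $r=\sqrt{\tau/c_0}$ and $L_0=c_0^{-1/2}$. Then $|t|\ge\tau$ and $(x,t)\in U(|t|)$. At this point $W\ge c|t|^\gamma$, so $\Lambda\le C\tau^{-\gamma}\|k^+\|_{\tau,\gamma}$. Finally $k\le2\Lambda\Theta Rg$ everywhere, and we let $\lambda\to0$.
\end{proof}

\begin{corollary}\label{blow}
Let $k$ be admissible.
\begin{enumerate}[(a)]
\item If $\tau\sup_{U(\tau)}|k^+|\to0$ as $\tau\to\infty$, then $k\le0$.
\item Let $\gamma\in[-\frac34,\eps]$ not be a rate, and suppose $\|k\|_{\tau,\gamma}<\infty$. For $\sigma\ge\tau\ge\tau_0$, with constants independent of $k$,
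\[
\|k\|_{\tau,\gamma}\le CI_k(\tau),\qquad I_k(\sigma)\le C(\sigma/\tau)^\gamma I_k(\tau),
\]
and $|\nabla^jk|\le C_jI_k(\tau)\tau^{-j/2}(\rho/\sqrt\tau)^{B_j}$ at time $-\tau$. In any blow-down, a sequence of such solutions with $I_{k_l}(1)=1$ subconverges smoothly to a sum of modes of rates less than $\gamma$, and $I_{k_l}(\sigma)$ converges for all $\sigma>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), let $\tau\to\infty$ in Proposition \ref{local} with $\gamma=0$.

For (b), let $\tau_l\to\infty$ and $\|k_l\|_{\tau_l,\gamma}=1$. Proposition \ref{local}, applied to $\pm k_l$, gives polynomial bounds in the blow-down. Hence $k_l$ subconverges, with convergence of all $I_{k_l}(\sigma)$, to a sum of modes of rates less than $\gamma$. It suffices to show that this limit is nonzero. Choose $\sigma_l\ge\tau_l$ at which the supremum defining the norm is attained up to a factor $2$. If $\sigma_l/\tau_l$ is bounded, we are done. Otherwise blow down $(\sigma_l/\tau_l)^{-\gamma}k_l$ by $\sigma_l$. We obtain a nonzero solution on $\cC$ with $|k|\le CR\rho^{2\gamma+2}$, and hence with $I_k(\sigma)\le C\sigma^\gamma$ for all $\sigma>0$. This is impossible, since $\gamma$ is not a rate.
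\end{proof}

By \eqref{grow}, part (b) applies to $L_Xg$, $X\in\cX$, with $\gamma=\eps$, and to $\nabla^2u$, $u\in\cL$, with $\gamma=-\frac12+\eps$.

\section{Proof of the symmetry theorem}

We first show that the curvature between different spheres decays at a definite rate.

\begin{lemma}\label{mixed}
In a blow-down by $\tau_l$, let $\omega=e_i\wedge e_j$, $i\ne j$, be given at a point of $\cC$ at time $-1$. Then there are $2$-vectors $\omega_l\to\omega$, at points converging to the given one, with $\Rm(\omega_l,\omega_l)\le\tau_l^{-3/4}$ in the rescaled flows.
\end{lemma}

\begin{proof}
Recall that $\Box\Rm=2(\Rm^2+\Rm\#\Rm)$, where the symmetric bilinear product $\#$ of two nonnegative operators is nonnegative \cite{H86,BW}. On a bounded domain consider the equation
\begin{equation}\label{Z}
\Box Z=2(2\Rm-Z)\#Z
\end{equation}
for symmetric operators on $\Lambda^2$, with zero lateral values. The difference $S=\Rm-Z$ satisfies $\Box S=2(\Rm^2+S\#S)$. So the inequalities $0\le Z\le\Rm$ are preserved.

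On $\cC$ the linearized equation is $\Box Z=4\Rm\#Z$. The trace of $Z$ over each of the blocks
\[
T_i\wedge T_j,\qquad T_i\wedge\R^m,\qquad\Lambda^2\R^m,\qquad\Lambda^2T_i
\]
solves a scalar equation $\Box h=\lambda h/\tau$. The values of $\lambda$ are $2$, $1$, $0$ and $\frac{2(d_i-2)}{d_i-1}$, respectively. This follows from $(\Rm\#\Rm)_{abab}=\sum_cK_{ac}K_{bc}$ for diagonal operators, together with the symmetry of the trilinear form $\langle A\#B,C\rangle$. Let $\tr'$ be the trace over all the blocks $T_i\wedge T_j$, $i\ne j$, defined on $M$ through the charts $\Phi_\tau$. It is the part of the trace with the largest $\lambda$.

Fix $C_1\ge2$. Say that $\mathcal P(\tau,a)$ holds if there is a smooth $Z$ on $\mathsf B(\tau)$ at time $-\tau$ with
\[
0\le Z\le\Rm,\qquad\tr'Z=a,\qquad\tr Z\le C_1a .
\]
This forces $a\tau\le\tau\tr'\Rm=o(1)$ as $\tau\to\infty$. For large $L$ and large $\tau$ we claim that
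\begin{equation}\label{P}
\mathcal P(\tau,a)\Longrightarrow\mathcal P(\tau/2,2^{15/8}a).
\end{equation}
Indeed, solve \eqref{Z} with data $\chi Z$ as in \eqref{mass}. In any blow-down, $Z/a$ converges to a solution of the linearized equation. At time $-\frac12$ on $\mathsf B(\frac12)$, that solution has $\tr'\ge4(1-\theta)$, and its ratio $\tr/\tr'$ is less than $C_1$ by a definite amount. Multiplying $Z$ by a function with values in $(0,1]$ gives \eqref{P}.

If the lemma fails, then $\Rm\ge\tau_l^{-3/4}$ on a fixed neighborhood of $\omega$ in the bundle $\Lambda^2$. Truncate $\Rm$ by \eqref{trunc} with $a=\tau_l^{-3/4}$, cut off near the given point, and solve \eqref{Z} up to time $-\frac12$. The Dirichlet heat kernel is positive, so we obtain $\mathcal P(\tau_l/2,c\tau_l^{-7/4})$ in the original flow, for some fixed $C_1$. Iterate \eqref{P} down to a bounded scale. The resulting value of $a$ is at least $c\tau_l^{15/8-7/4}\to\infty$, which contradicts $Z\le\Rm$.
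\end{proof}

Next we select the elements of $\cX$ that should be rotations. Rescale by $\tau$, and let $1,u^1,\dots,u^m$ be an orthonormal basis of $\cL$ at time $-1$. Let $\mathbf n_\tau(X)$ be the following list of numbers, computed at time $-1$:
\begin{enumerate}[(i)]
\item the $L^2(\nu)$ inner products of the functions $X(u^\alpha)$ with this basis;
\item the integrals of $\varphi\,\tr_{T_j}L_Xg$ over $N\times\{|\zeta|\le1\}$ in the chart $\Phi_\tau$, where $1\le j\le p$ and $\varphi$ runs through an orthonormal basis of first harmonics on $S^{d_j}$.
\end{enumerate}
On the space of Lemma \ref{modes}(b), the limit of $\mathbf n_\tau$ is surjective and has kernel $\mathfrak g$. So for large $\tau$ the space $Y(\tau)=\ker\mathbf n_\tau\subset\cX$ has dimension $\dim\mathfrak g$, and it blows down to $\mathfrak g$. Put
\[
\delta(\tau)=\max\{I_{L_Xg}(\tau):X\in Y(\tau),\ I_X(\tau)=\sqrt\tau\}.
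\]

\begin{lemma}\label{pure}
In a blow-down, let $X_l\in Y(\tau_l)$ have bounded norm $I_{X_l}(1)$. Put $h_l=L_{X_l}g$ and $s_l=I_{h_l}(1)$. Then $|\mathbf n_{\tau_l/2}(X_l)|\le o(1)s_l$. If $s_l>0$, then $h_l/s_l$ subconverges to a nonzero tensor
\begin{equation}\label{hinf}
h=\sum_{i\ne j}\tau^{b_j-1}\varphi_{ij}\,g_i,
\end{equation}
where $\varphi_{ij}$ is a first harmonic on $S^{d_j}$.
\end{lemma}

\begin{proof}
The function $\xi=X_l(u^\alpha)$ satisfies $\Box\xi=-\langle h_l,\nabla^2u^\alpha\rangle$. By Corollary \ref{blow}(b) and \eqref{eta},
\[
I_{\Box\xi}(\sigma)\le o(1)s_l\,\sigma^{-\frac12+2\eps}\qquad\text{uniformly in }\sigma\ge\tfrac12 .
\]
By (i), $\xi$ is orthogonal to $\cL$. Lemma \ref{inhom}, \eqref{duh} and interior estimates give
\begin{equation}\label{Xu}
X_l(u^\alpha)=o(s_l)
\end{equation}
in $L^2(\nu_t)$ for $-2\le t\le-\frac12$, and in $C^1_{\rm loc}$ at $t=-1$.

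If $s_l=0$, then $h_l\equiv0$ by Corollary \ref{blow}(b) and Proposition \ref{local}, so $\xi=0$ and we are done. Otherwise $h_l/s_l$ subconverges to a nonzero combination $h$ of the modes in Lemma \ref{modes}(c). By (ii), it has no term $\varphi g_j$ with $\varphi$ a harmonic on the same sphere $S^{d_j}$.

Suppose that functions $F_l$ converge locally uniformly to a constant $F_\infty$ at time $-1$, and that $X_l(F_l)/s_l\to F'$. For a compactly supported $\phi=\phi(u^1,\dots,u^m)$ in the chart,
\[
\int X_l(F_l)\,\phi=-\int(F_l-F_\infty)\big(\phi\operatorname{div}X_l+X_l(\phi)\big)=o(s_l),
\]
by \eqref{Xu} and $\operatorname{div}X_l=O(s_l)$. Thus $F'$ has mean zero on each copy of $N$. We apply this twice.

First take $F_l=\langle\nabla u^\alpha,\nabla u^{\alpha'}\rangle$. By \eqref{Xu}, $F'=-h(\nabla u^\alpha,\nabla u^{\alpha'})$. So $h$ has no $\R^m$ block.

Second, consider the function $\Pi\mapsto\sum_{a,b}R_{abab}$ on $d_i$-planes, the sum being over an orthonormal basis of $\Pi$. On $\cC$ it has a nondegenerate local maximum at $T_i$. Let $F_l$ be its value at the nearby local maximum. This is a smooth diffeomorphism-invariant function of the metric, so $F'$ is its linearization in the direction $h$. Write $h=\sum_jf_jg_j$. Since $T_i$ is a critical point and the spheres are totally geodesic, $F'$ is the linearized scalar curvature of $S^{d_i}$:
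\[
F'=-\tfrac{d_i}2f_i-(d_i-1)\Delta_{S^{d_i}}f_i .
\]
Hence $f_i$ has mean zero on each copy of $N$, and the modes $\tau^{-1}Qg_i$ are absent. This proves \eqref{hinf}.

The tensor \eqref{hinf} contributes nothing to the integrals (ii) at any time, and its form is preserved by isometries of $\cC$. Together with \eqref{Xu}, this gives the estimate for $\mathbf n_{\tau_l/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sym}]
\setcounter{claim}{0}

\begin{claim}
$\delta(\tau/2)\le\sqrt2\,\delta(\tau)$ for large $\tau$.
\end{claim}

Let $\tau_l\to\infty$, and let $X_l\in Y(\tau_l/2)$ realize $\delta(\tau_l/2)$. Blow down by $\tau_l$ and write $X_l=X_l'+X_l''$, with $X_l'\in Y(\tau_l)$ and $X_l''\perp Y(\tau_l)$. Let $s_l=I_{L_{X_l'}g}(1)$. Both $Y(\tau_l)$ and $Y(\tau_l/2)$ converge to $\mathfrak g$, which has rate $\frac12$. So $I_{X_l'}(1)\to1$, $s_l\le(1+o(1))\delta(\tau_l)$, and $\mathbf n_{\tau_l/2}$ is uniformly injective on $Y(\tau_l)^\perp$. Lemma \ref{pure} gives $I_{X_l''}(1)\le o(1)s_l$, and hence $I_{L_{X_l''}g}(\frac12)\le o(1)s_l$. By \eqref{hinf},
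\[
\delta(\tau_l/2)\le\big(2^{1-\min b_j}+o(1)\big)s_l .
\]
The claim follows, since $b_j>\frac12$.

\begin{claim}
$\delta(\tau)=0$ for large $\tau$.
\end{claim}

Otherwise Claim 1 gives $\tau_l\to\infty$ and $X_l\in Y(\tau_l)$ of unit norm with $s_l\ge c\tau_l^{-1/2}$. Let $h$ be the limit \eqref{hinf}. If $p=1$, it is zero, which is a contradiction. If $p\ge2$, the linearized curvature tensor at time $-1$ satisfies
\[
\Rm'(h)(e_i\wedge e_j,e_i\wedge e_j)=-\tfrac12\big(\nabla^2_{e_j,e_j}h(e_i,e_i)+\nabla^2_{e_i,e_i}h(e_j,e_j)\big)=\frac{\varphi_{ij}}{4(d_j-1)}+\frac{\varphi_{ji}}{4(d_i-1)} .
\]
The last two terms are functions on different spheres, so this is nonzero for some $\omega=e_i\wedge e_j$ at some point. Take $\omega_l\to\omega$ from Lemma \ref{mixed}. Let $\phi_\theta$ be the flow of $X_l$ at time $-1$, and put $f_l(\theta)=(\phi_\theta^*\Rm)(\omega_l,\omega_l)$. Then $f_l\ge0$ and $f_l(0)\le\tau_l^{-3/4}=o(s_l)$. On the other hand, $L_{X_l}\Rm=\Rm'(h_l)$. So $f_l'$ has one sign and $|f_l'|\ge cs_l$ on a fixed interval around $0$. Then $f_l$ is negative at one end of this interval, a contradiction.

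\medskip
Thus $L_Xg\equiv0$ for $X\in Y(\tau)$. A Killing field satisfies $\Delta X+\Ric(X)=0$, so a caloric Killing field is independent of time. By Lemma \ref{inhom}, $X$ also annihilates $\cL$. Let $\mathfrak h$ be the Lie algebra of all vector fields that are Killing for every $g(t)$ and annihilate $\cL$. Normalized by their $1$-jets at $q_\tau$, the elements of $\mathfrak h$ blow down to Killing fields of $\cC$ that annihilate $\zeta$, that is, to elements of $\mathfrak g$. So $\dim\mathfrak h\le\dim\mathfrak g$, and $\mathfrak h=Y(\tau)$ blows down to $\mathfrak g$. Since semisimple Lie algebras are rigid \cite{NR}, there are isomorphisms $\mathfrak g\to\mathfrak h$ that converge to the identity in the blow-down. As $M$ is complete, they integrate to isometric actions of the compact universal cover of $G$.

The level sets of $(u^1,\dots,u^m)$ near $q_\tau$ are invariant and converge smoothly to $N$. By Palais's theorem \cite{Pa}, for large $\tau$ the action on each of them is conjugate to the standard one. These level sets fill an open set. Hence the action descends to $G$ and has principal orbit $N$. The isotropy group $H=\prod SO(d_i)$ acts trivially on the normal space of a principal orbit, and acts on the $T_i$ by inequivalent nontrivial irreducible representations. So the normal spaces are tangent to the fixed set of $H$, and the metric is multiply warped.
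\end{proof}

\section{Proof of the main theorem}

Assume now that $M$ is noncompact and $\Rm>0$. By Section 5, the elements of $\cL$ are $G$-invariant. Put
\[
w_i=\frac{r_i^2}{2(d_i-1)},\qquad z_i=\log w_i .
\]
The function $w_i$ is a sum of squared lengths of Killing fields, so it is smooth on $M$. The warped product formulas, and hence all identities below, extend by continuity to the set where all $w_i>0$. They give
\begin{equation}\label{warp}
\Box z_i=-\frac1{w_i},\qquad\nabla^2z_i=-B_i+\frac12\sum_j\langle\nabla z_i,\nabla z_j\rangle g_j,\qquad\sec(e_i,e_j)=-\frac14\langle\nabla z_i,\nabla z_j\rangle
\end{equation}
for $i\ne j$ in the last formula. Here $B_i$ is horizontal, and $B_i\ge0$ because $r_i$ is concave on the base. Also $|\nabla r_i|\le1$.

\begin{lemma}\label{obtuse}
At a point where all $w_i>0$, let $V=\sum\lambda_i\nabla w_i$ satisfy $\langle V,\nabla w_i\rangle\ge0$ for all $i$. Then all $\lambda_i\ge0$.
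\end{lemma}

\begin{proof}
Since $M$ is noncompact, there is a ray $\gamma$ from the point that minimizes the distance to its orbit. It is horizontal and has no focal points, so the $r_i$ stay positive along it. They are strictly concave along $\gamma$, so $\langle\nabla w_i,\gamma'(0)\rangle>0$ for all $i$. Write $V=V_+-V_-$ according to the signs of the $\lambda_i$. By \eqref{warp}, $\langle V_+,V_-\rangle\le0$. Hence $0\le\langle V,V_-\rangle\le-|V_-|^2$, and $V_-=0$. Pairing with $\gamma'(0)$ shows that no $\lambda_i$ is negative.
\end{proof}

Let $\cL_0=\cL/\R$, a space of dimension $m$, and put $J_u=I_{\nabla^2u}$. Since $\Rm>0$, a nonzero $u\in\cL_0$ has $\nabla^2u\not\equiv0$, so $J_u(\tau)>0$ for $\tau\ge\tau_0$. Put $\gamma'=-\frac12-\eps$ and
\[
\cV=\{u\in\cL_0:J_u(\tau)=O(\tau^{\gamma'})\},
\]
and fix a complement $E$ of $\cV$.

\begin{lemma}\label{dich}
Normalized blow-down limits of Hessians of elements of $\cV$ have the form $\frac1{2\tau}\sum c_ig_i$ with constants $c_i$. Those of elements of $E$ have the form $\frac1{2\tau}\sum\ell_ig_i$ with linear functions $\ell_i(\zeta)$. Uniformly for $u$ of length one in a fixed norm, $J_u=\tau^{-1+o(1)}$ on $\cV$, $J_u=\tau^{-1/2+o(1)}$ on $E$, and $I_{\nabla u}=\tau^{o(1)}$.
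\end{lemma}

\begin{proof}
By Corollary \ref{blow}(b), only the rates $-1$ and $-\frac12$ occur in the limits, and only $-1$ occurs for $\cV$. The argument for \eqref{three} shows that, for $\tau\ge\tau_0$,
\[
J_u(2\tau)\le2^{\gamma'}J_u(\tau)\quad\Longrightarrow\quad J_u(\tau)\le2^{\gamma'}J_u(\tau/2).
\]
If the inequality on the left held for unit vectors $u_l\in E$ at scales $\tau_l\to\infty$, then $J_{u_l}(\tau)\le C\tau^{\gamma'}$ on $[\tau_0,\tau_l]$. A limit of the $u_l$ would lie in $E\cap\cV$, which is absurd. So limits coming from $E$ satisfy $I(2\sigma)\ge2^{\gamma'}I(\sigma)$ for all $\sigma>0$, and contain no mode of rate $-1$. The growth estimates follow by taking ratios at consecutive dyadic scales, and from \eqref{eta}.
\end{proof}

Since $\frac d{d\tau}I_{\nabla u}^2=2J_u^2$, the limit $\langle u,u'\rangle=\lim_{t\to-\infty}\int\langle\nabla u,\nabla u'\rangle\,d\nu_t$ is an inner product on $\cV$. The next proposition says that the coefficients $c_i$ do not drift as the scale changes.

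\begin{proposition}\label{const}
There is an injective linear map $c:\cV\to\R^p$ such that $\langle\nabla u,\nabla w_i\rangle\to c_i(u)$ in every blow-down. If all $c_i(u)\ge0$, then $\nabla^2u\ge0$. If all $c_i(u)=1$, then $\nabla^2u=\Ric$.
\end{proposition}

\begin{proof}
\setcounter{claim}{0}
We may assume $\cV\ne0$. Let $k$ be $\nabla^2u$ with $u\in\cV$, or $\Ric$. Put $\psi_i=2w_ik(e_i,e_i)$, which is $\langle\nabla u,\nabla w_i\rangle$ or $-\partial_tw_i$, respectively. Differentiating $\Box z_i=-1/w_i$ along $\nabla u$, or in time, gives
\[
\Box\big(k(e_i,e_i)\big)=k(e_i,e_i)/w_i-\langle k,\nabla^2z_i\rangle .
\]
Since $\Box w_i=-1-w_i|\nabla z_i|^2$, it follows that
\begin{equation}\label{psi}
\Box\psi_i=-2w_i\langle k,\nabla^2z_i\rangle+|\nabla z_i|^2\psi_i-2\langle\nabla z_i,\nabla\psi_i\rangle .
\end{equation}
Let $\chi=\prod_i\chi_0(w_i/\tau)$, where $\chi_0$ is supported in $[\frac12,2]$ and equals $1$ near $1$. Put
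\[
\Psi_i(\tau)=\int\chi\psi_i\,d\nu_{-\tau},\qquad\text{so that}\qquad\Psi_i'=-\int\Box(\chi\psi_i)\,d\nu_{-\tau}.
\]
By Corollary \ref{blow}(b), the function $\eta$ of \eqref{eta} satisfies $\eta(\sigma)\le C(\sigma/\tau)^\eps\eta(\tau)$ for $\sigma\ge\tau$, and its values on $[\tau,2\tau]$ are comparable. In this proof, $O(a)$ denotes a quantity bounded by $Ca\rho^B$ for some fixed $B$, in the flow rescaled so that $\tau=1$.

\begin{claim}
The functions $1-\chi$, $\nabla\chi$, $\Box\chi$ are $O(\eta^3)$. On the support of $\chi$, $\nabla^jz_i=O(\eta)$ for $j=1,2,3$.
\end{claim}

Choose a basis $u^\alpha$ of $\cL_0$ with gradients orthonormal in $L^2(\nu_{-1})$. By Corollary \ref{blow}(b), $\nabla^2u^\alpha$ and its derivatives are $O(\eta)$. Integrating along geodesics from the center, we see that the $\nabla u^\alpha$ are almost orthonormal on $\{\rho\le\eta^{-\theta}\}$, for a small fixed $\theta>0$. There they span the horizontal space, and $\langle\nabla u^\alpha,\nabla z_i\rangle=2\nabla^2u^\alpha(e_i,e_i)$. This identity and its derivatives give $\nabla^jz_i=O(\eta)$ and $w_i=1+o(1)$ on that set, so $\chi=1$ there. Outside that set, $1\le\eta^3\rho^{3/\theta}$. All the quantities in question are $O(1)$, by $|\nabla r_i|\le1$ and the curvature bounds. This proves the claim.

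\begin{claim}
$\sum_j\eta(2^j)^2<\infty$.
\end{claim}

If $E=0$, then $\eta=\tau^{-1/2+o(1)}$ and we are done. Otherwise $\eta=\tau^{o(1)}$, and the Hessians of elements of $\cV$ are negligible compared with $\eta$. By Lemma \ref{dich}, in any blow-down at time $-1$,
\[
\eta^{-1}\nabla z_i\to-A_i\zeta,\qquad\eta^{-1}\nabla^2u^\alpha\to-\tfrac12\sum_j(A_j\zeta)_\alpha\,g_j ,
\]
where the $A_i$ are symmetric matrices with $\sum|A_i|^2\ge c$. The identity $\Ric(\nabla u^\alpha)=\operatorname{div}\nabla^2u^\alpha-\nabla\Delta u^\alpha$ shows that the horizontal block of $\Ric$ is $O(\eta)$, and that after division by $\eta$ it converges to $\frac12\sum d_jA_j$. Take $k=\Ric$. Then $\psi_i=1-w_i\Delta z_i$, so $\nabla\psi_i=O(\eta)$ and $\eta^{-1}\nabla\psi_i\to0$. By \eqref{warp}, \eqref{psi} and Claim 1, $\Box(\chi\psi_i)=O(\eta^2)$ and
\[
\eta^{-2}\Box(\chi\psi_i)\to\sum_jd_j\Big(\tr(A_iA_j)-\tfrac12\langle A_i\zeta,A_j\zeta\rangle\Big)+|A_i\zeta|^2 .
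\]
The Gaussian mean of the right side is $2|A_i|^2$. Hence $\sum_i\Psi_i'\le-c\eta^2/\tau$ for large $\tau$. Since $\Psi_i\to1$, we get $\int^\infty\eta^2\,d\tau/\tau<\infty$, which proves the claim.

\begin{claim}
For $k=\nabla^2u$ with $u\in\cV$, we have $|\Psi(2\tau)-\Psi(\tau)|\le C\eta(\tau)^2|\Psi(\tau)|$.
\end{claim}

By Lemma \ref{dich}, $\mu(\tau)=\tau J_u(\tau)$ is comparable to $|\Psi(\tau)|$, and $\mu(\sigma)\le C(\sigma/\tau)^\eps\mu(\tau)$ for $\sigma\ge\tau$. Rescale so that $\tau=1$, and normalize $k$ so that $\mu=1$.

Put $k^{\alpha\alpha'}=k(\nabla u^\alpha,\nabla u^{\alpha'})$. Every term of $\Box k^{\alpha\alpha'}$ contains a Hessian of $u^\alpha$ or $u^{\alpha'}$, or a contraction of $\Rm$ with $\nabla u^\alpha$. The latter is a commutator of third derivatives of $u^\alpha$. Hence $I_{\Box k^{\alpha\alpha'}}(\sigma)\le C\eta\sigma^{-2+4\eps}$ for $\sigma\ge1$, where $\eta$ is the value at the scale $1$. Also $I_{k^{\alpha\alpha'}}(\sigma)\to0$ as $\sigma\to\infty$. By \eqref{duh} and the proof of Claim 1, the horizontal block of $k$ has $L^2(\nu_t)$ norm at most $C\eta$ on the support of $\chi$, for $-2\le t\le-1$.

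Next let $\xi=\chi\psi_i-\Psi_i(1)$. By \eqref{psi} and Claim 1, $I_{\Box\xi}(\sigma)\le C\eta\sigma^{-1+2\eps}$. Lemma \ref{inhom} with $\gamma=\frac14$ gives $I_\xi\le C\eta$ on $[1,2]$. Integrating $\Box\xi^2=2\xi\Box\xi-2|\nabla\xi|^2$, we obtain
\[
\int_{-2}^{-1}\!\int|\nabla\xi|^2\,d\nu_t\,dt\le C\eta^2 .
\]
Insert these two estimates in \eqref{psi}, using \eqref{warp} and Claim 1. The Cauchy--Schwarz inequality bounds $\int_{-2}^{-1}\int|\Box(\chi\psi_i)|\,d\nu_t\,dt$ by $C\eta^2$, as claimed.

\medskip
By Claims 2 and 3, $\Psi(2^j)$ converges to a limit $c(u)$. By Lemma \ref{dich}, in every blow-down $\nabla^2u$ converges to $\frac1{2\tau}\sum c_i(u)g_i$, on the same scale on which $\Ric$ converges to $\frac1{2\tau}\sum g_i$. Apply Corollary \ref{blow}(a) to $\pm\nabla^2u$ and to $\pm(\nabla^2u-\Ric)$ to get the remaining assertions.
\end{proof}

It remains to show that $c$ is surjective. Define $a_i\in\cV$ by $\langle a_i,u\rangle=c_i(u)$. Since $c$ is injective, the $a_i$ span $\cV$. They represent the parts of the $\nabla w_i$ that lie in $\cV$. The parts that lie in $E$ are much larger, and the next lemma will allow us to cancel them.

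\begin{lemma}\label{orth}
In a blow-down, let nonzero elements $y_l\in E$ have the normalized Hessian limit $\frac1{2\tau}\sum\ell_ig_i$. Then the vectors $\nabla\ell_i$ are mutually orthogonal, and they are orthogonal to the limit $\cV_\infty\subset\R^m$ of the gradients of elements of $\cV$.
\end{lemma}

\begin{proof}
In the rescaled flows, normalize $I_{\nabla y_l}(1)=1$ and put $s_l=J_{y_l}(1)=\tau_l^{o(1)}$. Differentiating $\langle\nabla y_l,\nabla z_i\rangle=2\nabla^2y_l(e_i,e_i)$ and using $\nabla z_i\to0$, we get
\begin{equation}\label{Bl}
-s_l^{-1}B_i(\nabla y_l)\to\nabla\ell_i/\tau .
\end{equation}
For a unit $u\in\cV$, the same identity gives $|B_i(\nabla u)|\le\tau_l^{-1/2+o(1)}$ on compact sets. Since $B_i$ is symmetric, $\nabla\ell_i\perp\cV_\infty$.

For $i\ne j$ let $f=-\langle\nabla z_i,\nabla z_j\rangle\ge0$. By \eqref{warp},
\[
\Box f=\Big(\frac1{w_i}+\frac1{w_j}\Big)f+2\langle B_i,B_j\rangle+\frac12\sum_{i'}d_{i'}\langle\nabla z_i,\nabla z_{i'}\rangle\langle\nabla z_j,\nabla z_{i'}\rangle .
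\]
The terms with $i'\ne i,j$ are nonnegative, and the other two are at least $-o(1)f$. So $\Box f\ge2\langle B_i,B_j\rangle\ge0$ on compact sets for large $l$. The block $T_i\wedge T_j$ is an eigenspace of $\Rm$ with eigenvalue $f/4$. By Lemma \ref{mixed}, $f\le C\tau_l^{-3/4}$ at some point of a bounded region at time $-1$. Duhamel's formula on a bounded domain then gives an earlier point, in a fixed compact set, where $\langle B_i,B_j\rangle\le C\tau_l^{-3/4}$. At that point
\[
|B_iB_j|^2\le|B_i||B_j|\langle B_i,B_j\rangle=o(s_l^4).
\]
By \eqref{Bl}, $\langle\nabla\ell_i,\nabla\ell_j\rangle=0$.
\end{proof}

\begin{proposition}\label{exact}
Let $u=\sum\lambda_ia_i\in\cV$, where no $\lambda_i$ is zero. Then there is a point of space-time with all $w_i>0$ at which $\nabla u=\sum\lambda_i'\nabla w_i$, where each $\lambda_i'$ has the sign of $\lambda_i$.
\end{proposition}

\begin{proof}
Let $\tau_l\to\infty$. Choose a basis $y_l^\alpha$ of $E$ such that the tensors $\tau_l\nabla^2y_l^\alpha$ are orthonormal in $L^2(\nu_{-\tau_l})$. By Lemma \ref{dich}, in the charts at time $-\tau_l$ we have $|\nabla y_l^\alpha|\to0$ and $\langle\nabla y_l^\alpha,\nabla w_i\rangle\to\ell_i^\alpha$, where the tuples $(\ell_1^\alpha,\dots,\ell_p^\alpha)$ are linearly independent. These quantities are computed in the unscaled metric, and they converge smoothly on compact subsets of $\cC$.

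The gradients of elements of $\cL_0$ span the horizontal space. So the required identity is equivalent to the equations
\[
\sum_i\lambda_i'\langle\nabla w_i,\nabla u'\rangle=\langle\nabla u,\nabla u'\rangle\quad(u'\in\cV),\qquad\sum_i\lambda_i'\langle\nabla w_i,\nabla y_l^\alpha\rangle=\langle\nabla u,\nabla y_l^\alpha\rangle .
\]
By Proposition \ref{const}, they converge smoothly to
\[
\sum_i\lambda_i'a_i=u,\qquad\sum_i\lambda_i'\ell_i^\alpha(\zeta)=0 .
\]
Fix the position in $N$. Restrict $\zeta$ to $\cV_\infty^\perp$, and restrict $\lambda'-\lambda$ to $c(\cV)$. We then have $m$ equations in $m$ unknowns, with the solution $(\lambda',\zeta)=(\lambda,0)$. The first group of equations is nondegenerate in $\lambda'$, since the $a_i$ span $\cV$. Apply Lemma \ref{orth} to linear combinations of the $y_l^\alpha$. As no $\lambda_i$ vanishes, it shows that the linear forms $\sum_i\lambda_i\ell_i^\alpha$ are independent and vanish on $\cV_\infty$. Their number is $\dim E=\dim\cV_\infty^\perp$. So the solution is nondegenerate, and it persists for large $l$ by the implicit function theorem.
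\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $c$ is not surjective. Then
\[
\mathcal N=c(\cV)^\perp=\Big\{\lambda\in\R^p:\sum\lambda_ia_i=0\Big\}\ne0 .
\]
Let $I_0$ be the set of indices $i$ such that $\lambda_i=0$ for all $\lambda\in\mathcal N$. For $i\in I_0$ there is $u_i\in\cV$ such that $c(u_i)$ is the $i$-th standard basis vector. Let $u=\sum_{i\in I_0}\theta_iu_i$ with generic $\theta_i>0$, and let $u=0$ if $I_0$ is empty. By Proposition \ref{const}, $\nabla^2u\ge0$. Hence $\langle\nabla u,\nabla w_i\rangle=2w_i\nabla^2u(e_i,e_i)\ge0$ for all $i$.

Write $u=\sum\lambda_ia_i$. For $i\in I_0$ we have $\lambda_i=\langle u,u_i\rangle$, which is nonzero by the choice of the $\theta_i$. After adding a suitable large element of $\mathcal N$ to $\lambda$, no $\lambda_i$ is zero and at least one is negative. Proposition \ref{exact} now contradicts Lemma \ref{obtuse}.

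So $c$ is an isomorphism, and $p=\dim\cV\le m$. Choose $f\in\cV$ with $c(f)=(1,\dots,1)$. By Proposition \ref{const}, $\Ric=\nabla^2f$ on $M\times(-\infty,0]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Decompose the flow into its de Rham factors. Reduced volume is multiplicative and at most one, so each nonflat factor has positive asymptotic reduced volume. It is therefore a $\kappa'$-solution \cite{P1}. Its asymptotic soliton is a factor of $\cC$, so it is again of the form \eqref{model}. By Berger's holonomy theorem and the strong maximum principle, a noncompact nonflat irreducible factor either has $\Rm>0$ or is K\"ahler (see \cite{CLN}). The K\"ahler case does not occur, by Li's classification \cite{Li}. So each such factor is a steady gradient soliton by Theorem \ref{main}, and so is their product.
\end{proof}

\end{document}
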